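\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qed}{\hfill$\square$\medskip}
\begin{document}

\title{Modulation of the Degasperis--Procesi equation and its zero dispersion limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the zero dispersion limit of the Degasperis--Procesi (DP) equation exists for all times, for bounded initial data with nonnegative momentum. No monotonicity, analyticity or decay is assumed, and the data are not replaced by a soliton ensemble. The limit is characterized by an obstacle problem in the spectral plane. We derive the DP Whitham equations with any number of phases, show that they are diagonal and hyperbolic, and prove that they govern the limit. The spectral problem of DP is of third order and is not self-adjoint. The role of self-adjointness is taken by an invariant complex cone and by a maximum principle that couples the spectral parameters $z$ and $-z$.
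\end{abstract}

\section{Introduction}

In 1999 A. Degasperis and M. Procesi \cite{DP} isolated, by a test of asymptotic integrability, the equation
\[
u_t+3\nu u_x+4uu_x=\ep^2(u_{xxt}+3u_xu_{xx}+uu_{xxx}).
\]
It describes shallow water waves with the same accuracy as the Camassa--Holm (CH) equation \cite{CH,CL}. The substitution $u\mapsto u(x-\nu t,t)+\nu$ removes the constant $\nu$ and gives
\begin{equation}\label{dp}
m_t+um_x+3u_xm=0,\qquad m=u-\ep^2u_{xx}.
\end{equation}
The CH equation has $2$ in place of $3$. Both equations are integrable, but the spectral problem of CH is self-adjoint and of second order, whereas that of DP is \cite{DHH}
\begin{equation}\label{spec}
\ep\psi_x-\ep^3\psi_{xxx}=zm\psi .
\end{equation}
It has been used to construct multipeakons \cite{LS} and algebro-geometric solutions \cite{HZFQ}, and to solve the Cauchy problem at fixed $\ep$ \cite{BS}.

For $\ep=0$, (\ref{dp}) is the Hopf equation $u_t+4uu_x=0$, whose solutions break in finite time. For small $\ep$ one expects rapid oscillations after breaking, with parameters that obey Whitham's modulation equations \cite{W,FFM}. For the Korteweg--de Vries equation this picture was established by P. Lax and C. Levermore \cite{LL}, who replaced single-hump data by reflectionless ones, and was extended in \cite{Ve,DVZ}. There are analogous theories for the nonlinear Schr\"odinger equations \cite{JLM,KMM}, the Toda lattice \cite{DM,AN}, and the Benjamin--Ono and intermediate long wave equations \cite{Ge,Mi}. Soliton ensembles for a $3\times3$ Lax pair are studied in \cite{BJM}.

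S. Abenda and T. Grava \cite{AG} derived the one-phase modulation equations of CH. They raised the question whether these equations really describe the Cauchy problem with slowly varying data; see \cite{GPT,AGK,JO} for later work on them. We know of no result on this question, past the breaking time, for DP or for any other equation with a third order scalar spectral problem.

In this work we answer the question for DP. We consider initial data with
\begin{equation}\label{hyp}
m_0^\ep\in C_b^\infty(\R),\qquad m_0^\ep\ge0,\qquad u_0^\ep=(1-\ep^2\partial_x^2)^{-1}m_0^\ep\le M ,
\end{equation}
where $C_b^\infty$ means smooth with all derivatives bounded, and only $M$ is required to be independent of $\ep$. Suppose that $u_0^\ep\to u_0$ in $L^1_{loc}$. We prove (Theorem~\ref{slow}) that for every $t\ge0$ the solutions converge weakly to
\[
\bar u(x,t)=-2\,\partial_x\partial_z h(x,t,0),
\]
where $h(x,t,\cdot)$ is the unique solution of an obstacle problem in which $x$ and $t$ are parameters. This covers every fixed datum $u_0\in C_b^\infty$ with $\inf u_0>0$, whether periodic, step-like or with many humps. It is a case of Theorem~\ref{main}, which also allows the data to oscillate on the scale $\ep$.

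The $N$-phase modulation equations of DP live on a trigonal curve of genus $2N$. We show that they take the Riemann invariant form
\begin{equation}\label{whitham}
\partial_t\lambda_j+v_j(\lambda)\,\partial_x\lambda_j=0,\qquad j=1,\dots,2N+1,
\end{equation}
with real speeds (Theorem~\ref{RI}). They are linked to the Cauchy problem in both directions. For continuous $u_0$ the limit satisfies the modulation equations in conservation form, relative to a closed set of bands $E(x,t)$. It satisfies (\ref{whitham}) wherever the bands are finite in number and have $C^1$ edges (Theorem~\ref{direct}). Conversely, a classical solution of (\ref{whitham}) that matches the data is the limit (Theorem~\ref{converse}). In particular, Whitham's theory is valid for modulated periodic waves of any amplitude.

Our method uses no inverse scattering. We study the exponential growth rates of the Lax pair between two points of the $(x,t)$-plane. The absolute value of the difference of two of these rates is subharmonic in $z$, and this acts as an entropy condition, much like the inequalities of Kruzhkov \cite{Ku}. Floquet exponents and their subharmonicity are classical tools for Schr\"odinger operators \cite{JM,CS}. The total positivity of (\ref{spec}) was discovered by H. Lundmark and J. Szmigielski \cite{LS}; we use it through complex cones, an idea due to H. Rugh \cite{Ru}. The kernel of our obstacle problem is related to the Cauchy two-matrix model \cite{BGS}, and the form of the modulation equations follows the general scheme of \cite{FFM,Kr}.

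Three things are not proved here. We do not treat momenta that change sign. We do not show that the number of bands is always finite. Finally, we obtain weak limits only, and not pointwise asymptotics inside the oscillatory zone.

\section{The Lax pair and its invariant splitting}

In this section we split the solutions of the Lax pair into three families and derive bounds that are uniform in $\ep$. In terms of $Y=(\psi,\ \psi+\ep\psi_x,\ \ep\psi_x+\ep^2\psi_{xx})^T$, the Lax pair of \cite{DHH} is, up to a scalar factor,
\begin{equation}\label{lax}
\ep Y_x=AY,\qquad \ep(Y_t+uY_x)=VY,
\end{equation}
\[
A=\begin{pmatrix}-1&1&0\\0&0&1\\-zm&0&1\end{pmatrix},\qquad
V=\begin{pmatrix}\ep u_x&1/z&-1/z\\u+\ep u_x&1/z&-1/z\\0&u+\ep u_x&-\ep u_x\end{pmatrix}.
\]
Let $T(X',X;z)$ be the transfer matrix from $X=(x,t)$ to $X'=(x',t')$. It is holomorphic in $z\ne0$, and entire if $t=t'$. Its determinant is $\exp((t'-t)/(\ep z))$. If $Y$ and $\tilde Y$ solve (\ref{lax}) with parameters $z$ and $-z$, direct differentiation shows that
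\[
B(Y,\tilde Y)=Y_2\tilde Y_2-Y_1\tilde Y_3-Y_3\tilde Y_1
\]
is constant in $x$ and $t$.

We first consider the $x$-equation alone, with $\ep=1$.

\begin{lemma}\label{split}
Let $m\ge0$ and $\int_x^{x+1}m\le K$ for all $x$. There are $r=r(K)>0$ and rank one projectors $\Pi_j(x,z)$, $j=1,2,3$, which annihilate each other, sum to the identity and are invariant under $T$. With $D=\C\setminus[r,\infty)$, they have the following properties.
\begin{enumerate}
\item[(i)] $\Pi_1$ is holomorphic in $D$, and $\Pi_3(-z)$ is the $B$-adjoint of $\Pi_1(z)$.
\item[(ii)] The range of $\Pi_1$ is spanned by $f=(1,f_2,f_3)^T$, with $f_2=f_3=2$ at $z=0$. On compact subsets of $D$, the quantities $\Pi_1$, $f_j$ and $1/f_j$ are bounded by constants that depend only on $K$ and the set.
\item[(iii)] For nonreal $z$ and $x'\ge x$ one has $\|T(x',x)\|\le C(K,z)\,|T(x',x)f(x)|$.
\item[(iv)] If $m_n$ satisfy the same bound and $m_n\to m$ weakly as measures, then the corresponding vectors $f(x,z)$ converge.
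\end{enumerate}
\end{lemma}

To prove the lemma we begin with small $z$. For $z=0$ the matrix $A$ is constant, with eigenvalues $1,0,-1$. The eigenvalue $1$ has right and left eigenvectors $(1,2,2)^T$ and $(0,0,1)$. Transfer matrices over intervals of length at most one change by $O(z)$.

By the roughness of exponential dichotomies \cite{Co}, the splitting persists for $|z|\le r$. The projectors are holomorphic and change by $O(z)$, and the solutions in the range of $\Pi_j$ have exponential rates within $1/4$ of $2-j$. Since $B$ is constant, it vanishes on $\operatorname{Ran}\Pi_i(z)\times\operatorname{Ran}\Pi_j(-z)$ unless $i+j=4$. This gives (i) for small $z$.

The projectors come from a uniform contraction, so they converge whenever the transfer matrices converge locally uniformly. This happens in case (iv). Indeed the primitives $\int_0^xm_n$ converge locally uniformly, and after the substitution $Y_3\mapsto Y_3+zY_1\int_0^xm$ only the primitive appears in the equation.

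Next we continue $\Pi_1$ analytically. By conjugation it suffices to take $-z=|z|e^{i\theta}$ with $0\le\theta<\pi$. Let $\mathcal C$ be the set of columns $(\rho_je^{i\alpha_j})$ and $\mathcal C^*$ the set of rows $(\rho_je^{i\beta_j})$, where $\rho_j\ge0$ and
\[
\alpha_1\le\alpha_2\le\alpha_3\le\alpha_1+\theta,\qquad
\beta_3\le\beta_2\le\beta_1\le\beta_3+\theta .
\]
Both sets are closed. For $x'\ge x$ the matrix $T(x',x)$ is a limit of products of positive diagonal matrices and of
\[
1+sE_{12},\qquad 1+sE_{23},\qquad 1+se^{i\theta}E_{31},\qquad s\ge0,
\]
where $E_{ij}$ are the matrix units. Each of these three factors moves one argument towards the next term of its chain of inequalities. Hence $T\mathcal C\subset\mathcal C$ and $\mathcal C^*T\subset\mathcal C^*$. The three numbers $\alpha_j+\beta_j$ differ pairwise by at most $\theta$, so
\begin{equation}\label{pair}
|\eta Y|\ge\cos(\theta/2)\sum_j|\eta_j|\,|Y_j|,\qquad \eta\in\mathcal C^*,\ Y\in\mathcal C .
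\end{equation}

Suppose that $m$ has compact support. Let $Y$ be the solution equal to $e^x(1,2,2)^T$ to the left of the support, and $\eta$ the adjoint solution equal to $e^{-x}(0,0,1)$ to its right. For small $z$ the growth rates show that $\Pi_1=Y\eta/(\eta Y)$.

For all $z$ as above we have $Y\in\mathcal C$ and $\eta\in\mathcal C^*$. The rows of $T$ are nonzero elements of $\mathcal C^*$, so by (\ref{pair}) no component of $Y$ vanishes. Then $\eta Y\ne0$, and
\[
|(\Pi_1)_{ij}|\le\frac{|Y_i/Y_j|}{\cos(\theta/2)} .
\]
The ratios $f_j=Y_j/Y_1$ map $\C\setminus[0,\infty)$ holomorphically into $\C\setminus(-\infty,0]$, and they are close to $2$ at $z=-r$. The Schwarz lemma gives (ii).

For general $m$ we truncate and apply Vitali's theorem, which also extends (iv) to all $z\in D$. We define $\Pi_3$ by (i) and put $\Pi_2=1-\Pi_1-\Pi_3$. The algebraic identities persist by analytic continuation. Finally (iii) follows from (\ref{pair}), applied to $f$ and to the rows of $T$. \qed

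\begin{proposition}\label{bound}
Under (\ref{hyp}) the solution of (\ref{dp}) is global and smooth, and
\[
m\ge0,\qquad |\ep u_x|\le u\le C,\qquad \int_x^{x+\ep}m\le C\ep ,
\]
with $C$ depending only on $M$. The projectors of $m(\cdot,t)$ are invariant under $T(X',X;z)$ for all $X,X'$.
\end{proposition}

By scaling we may take $\ep=1$. Local solvability in $C_b^\infty$ follows from the usual iteration for transport equations, because $u=\frac12e^{-|x|}*m$ has two more derivatives than $m$. The sign of $m$ is preserved. Hence $|u_x|\le u$, and $\sup u$ is comparable with $\sup_x\int_x^{x+1}m$. The solution continues as long as $u$ is bounded.

Fix a small $z>0$, depending only on $M$. Let $Y$ solve (\ref{lax}) and lie in the range of $\Pi_1$ at $t=0$, with $\psi=Y_1>0$ there. The matrix $V-uA$ is bounded on every closed strip of existence, so $Y\to0$ as $x\to-\infty$ for every $t$.

Consider a time at which $\psi>0$ on $\R$. The function $\phi=\psi-\psi_{xx}$ satisfies $\phi_x=zm\psi$, so it is nonnegative and nondecreasing. The same is true of
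\[
g(x)=\psi-\psi_x=\int_0^\infty e^{-s}\phi(x-s)\,ds .
\]
From $(e^{-x}\psi)_x=-e^{-x}g$ and $\psi>0$ we get
\[
\psi(x)\ge\int_0^\infty e^{-s}g(x+s)\,ds\ge\max\{g(x),\ \phi(x)/2\}.
\]
Thus $0\le\psi_x\le\psi$, $0\le\phi\le2\psi$ and $|Y|\le3\psi$. Positivity of $\psi$ therefore persists for a time that depends only on the bound for $V-uA$, and so it holds on the whole strip. Now
\[
z\int_{x-1}^xm\psi\le\phi(x)\le2\psi(x)\qquad\hbox{gives}\qquad \int_{x-1}^xm\le 2e/z .
\]
This proves the bounds and global existence.

For small $z\neq0$ the three ranges are characterized by their growth as $x\to\pm\infty$. The time evolution is bounded uniformly in $x$, so it preserves them. Invariance for the other $z$ follows by analytic continuation. \qed

From now on $r$, $D$ and the constants $C$ depend only on $M$.

\section{The zero dispersion limit}

In this section we prove that the limit exists and characterize it. Let $Y$ be the solution of (\ref{lax}) in the range of $\Pi_1$ whose first component $\psi^\ep$ equals $1$ at $x=t=0$. Then $\ep\,d\log\psi^\ep=p^\ep dx+q^\ep dt$, where
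\begin{equation}\label{pq}
p^\ep=f_2-1,\qquad q^\ep=\frac{f_2-f_3}{z}+\ep u_x-up^\ep .
\end{equation}
These functions are holomorphic in $D$ and bounded on its compact subsets, uniformly in $x,t,\ep$. They generate conserved densities and currents of DP. We put
\[
h^\ep(x,t,z)=\ep\log|\psi^\ep(x,t,z)| .
\]

We write $\HH=\{\re z>0\}$ and
\[
\cL g(z)=2g(z)-g(-z).
\]
A real function is called symmetric if $g(\bar z)=g(z)$. It is called subharmonic if it becomes so after a modification on the real axis. At $z=0$, the derivative $\partial_z$ is taken along the real axis.

\begin{theorem}\label{main}
Assume (\ref{hyp}), and suppose that $h^\ep(y,0,z)\to h_0(y,z)$ for all $y\in\R$ and $z<0$, hence for all $z\in D$. For each $x\in\R$ and $t\ge0$ there is exactly one locally bounded symmetric function $h=h(x,t,\cdot)$ on $\C$, harmonic outside some half-line $[r',\infty)$ with $r'>0$, such that
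\begin{enumerate}
\item[(A1)] $h(0)=x$;
\item[(A2)] $h-h_0(y,\cdot)$ is bounded for some $y\in\R$;
\item[(A3)] $\big|\cL(h-h_0(y,\cdot))-t\re(1/z)\big|$ is subharmonic in $\HH$ for every $y\in\R$.
\end{enumerate}
As $\ep\to0$, $h^\ep\to h$ locally uniformly in $(x,t)$ and $z\in D$, and
\begin{equation}\label{weak}
u^\ep\rightharpoonup\bar u=-2\,\partial_x\partial_zh|_{z=0},\qquad
(u^\ep)^2\rightharpoonup\partial_t\partial_zh|_{z=0}.
\end{equation}
The first limit holds weak-$*$ in $L^\infty(\R)$ for every $t$, and the second holds weak-$*$ in $L^\infty(\R\times\R_+)$.
\end{theorem}

Let $z_c=2/(3\sqrt3)$. Let $p_0(\zeta)$ be the root of $p-p^3=\zeta$ with $p_0(0)=1$, which is holomorphic in $\C\setminus[z_c,\infty)$.

\begin{theorem}\label{slow}
Assume (\ref{hyp}) and $u_0^\ep\to u_0$ in $L^1_{loc}$. Then Theorem~\ref{main} applies with
\begin{equation}\label{h0}
h_0(y,z)=\int_0^y\re p_0(zu_0(\xi))\,d\xi .
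\end{equation}
In particular the weak limit $\bar u$ exists for all times and depends only on $u_0$.
\end{theorem}

Every bounded measurable $u_0\ge0$ occurs here: it suffices to take for $m_0^\ep$ a mollification of $u_0$.

\subsection{Properties of the limit}

By (\ref{pq}) and the theorems of Montel and Arzel\`a--Ascoli, every sequence $\ep\to0$ has a subsequence along which $h^\ep$ converges locally uniformly. Let $h$ be such a limit, and put
\[
\Gamma(x,t,z)=\cL h(x,t,z)-t\re(1/z).
\]

\begin{lemma}\label{prop}
For all $X,X'$ and nonreal $z$:
\begin{enumerate}
\item[(a)] $|h(X',z)-h(X,z)|\le C(1+|z|^{1/3})|X'-X|$;
\item[(b)] $h$ and $\Gamma$ are nondecreasing in $x$;
\item[(c)] for each $(x,t)$ there is $y$ with $|y-x|\le Ct$ such that $h(x,t,\cdot)-h(y,0,\cdot)$ is bounded;
\item[(d)] $|\Gamma(X',\cdot)-\Gamma(X,\cdot)|$ is subharmonic in $\HH$.
\end{enumerate}
\end{lemma}

Fix a nonreal $z$ and write $\Delta$ for the increment from $X$ to $X'$. The matrix $T=T(X',X;z)$ multiplies the lengths of vectors in the range of $\Pi_j$ by some factor $\tau_j$. The projectors are uniformly bounded. Therefore, up to constant factors,
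\[
\tau_1\asymp\Big|\frac{\psi^\ep(X')}{\psi^\ep(X)}\Big|,\qquad
\tau_3(z)\,\tau_1(-z)\asymp1,\qquad \tau_1\tau_2\tau_3\asymp|\det T| .
\]
The second relation follows from the constancy of $B$ and Lemma~\ref{split}(i). So the limits $\delta_j=\lim\ep\log\tau_j$ exist, and
\begin{equation}\label{delta}
\begin{gathered}
\delta_1=\Delta h(z),\qquad \delta_3=-\Delta h(-z),\\
\delta_1+\delta_2+\delta_3=\Delta t\,\re(1/z),\qquad \delta_1-\delta_2=\Delta\Gamma .
\end{gathered}
\end{equation}

Along a particle path $\dot x=u$, the second equation of (\ref{lax}) gives
\[
\ep\log\|T^{\pm1}\|\le C(1+1/|z|)\,|\Delta t| .
\]
Taking for $y$ a limit point of the feet of these paths, we obtain (c). At fixed $t$ we conjugate $A$ by $\mathrm{diag}(1,\Lambda,\Lambda^2)$ with $\Lambda=(1+|z|)^{1/3}$. The result has norm at most $C\Lambda(1+m)$, so
\[
\ep\log\|T^{\pm1}\|\le C\Lambda(|\Delta x|+\ep).
\]
These two bounds give (a) away from $z=0$, and near $z=0$ it follows from (\ref{pq}).

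If $\Delta t=0$ and $\Delta x\ge0$, Lemma~\ref{split}(iii) shows that $\delta_1\ge\delta_2,\delta_3$. By (\ref{delta}) this gives (b).

To prove (d) we observe that $\Pi_3$ is holomorphic in all of $\HH$, including the positive axis. Hence
\[
\ep\log\|T(X',X;z)(1-\Pi_3(X,z))\|
\]
is subharmonic in $\HH$, and it is locally bounded above uniformly in $\ep$. Off the real axis it converges to $\max(\delta_1,\delta_2)$. This maximum is therefore subharmonic \cite[Theorem 4.1.9]{Ho}. The sum $\delta_1+\delta_2=\Delta t\re(1/z)+\Delta h(-z)$ is harmonic in $\HH$. So $|\delta_1-\delta_2|=2\max(\delta_1,\delta_2)-(\delta_1+\delta_2)$ is subharmonic. \qed

\subsection{Uniqueness}

The next lemma is the maximum principle of the problem. We write $G^+=\max(G,0)$.

\begin{lemma}\label{max}
Let $0<\rho<r$. Let $g$ be symmetric and harmonic in a neighbourhood of $\{|z|\ge\rho\}\setminus[r,\infty)$, and put $G=\cL g$. Suppose that $g$ is bounded above in $\{\re z\le0,\ |z|\ge\rho\}$, and that $G^+$ is bounded and subharmonic in $\HH\cap\{|z|>\rho\}$. If $g\le c$ and $G\le c$ on $|z|=\rho$, where $c\ge0$, then $g\le c$ for $|z|\ge\rho$ and $G\le c$ in $\HH\cap\{|z|\ge\rho\}$.
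\end{lemma}

Let $\ell=\delta\log(|z|/\rho)$ with $\delta>0$. Let $c'$ be the larger of $c$ and the maximum of $g-\ell$ on the part $|z|\ge\rho$ of the imaginary axis. On that axis $G=g$, by symmetry.

The ordinary maximum principle gives $g-\ell\le c'$ in the left half of $\{|z|\ge\rho\}$ and $G^+-\ell\le c'$ in the right half. Since $g(z)=\frac12(G(z)+g(-z))$, we have $g-\ell\le c'$ in the right half too.

If $c'>c$, then $g-\ell$ attains its maximum at a point of the imaginary axis with $|z|>\rho$, where it is harmonic. It is then constant, which is impossible because it tends to $-\infty$ along that axis. So $c'=c$, and we let $\delta\to0$. \qed

We also need a truncation criterion. For $F\in H^1_{loc}\cap L^\infty_{loc}$, the function $F^+$ is subharmonic if and only if
\begin{equation}\label{kato}
\int\nabla F\cdot\nabla\chi\le0
\end{equation}
for every bounded, compactly supported $\chi\in H^1$ with $\chi\ge0$ that vanishes on $\{F\le0\}$. Necessity holds because $\nabla\chi=0$ almost everywhere on $\{\chi=0\}$. For sufficiency take $\chi=\chi_0\min(F^+/\delta,1)$, with $\chi_0\ge0$ smooth, and let $\delta\to0$.

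\begin{lemma}\label{trunc}
Let $F$ be symmetric, locally bounded in $\HH$ and harmonic off the real axis. If $|F|$ is subharmonic, then $F\in H^1_{loc}(\HH)$, and $F^+$ and $(-F)^+$ are subharmonic.
\end{lemma}

A locally bounded subharmonic function is in $H^1_{loc}$, and $|\nabla F|=|\nabla|F||$ almost everywhere. So $F$ is in $H^1$ up to the real axis from both sides, and its two traces agree by symmetry. Testing the subharmonicity of $|F|$ with $\chi$ gives (\ref{kato}) for $F$ and for $-F$. \qed

We now prove the uniqueness in Theorem~\ref{main}. Let $h$ satisfy (A1)--(A3) at $(x,t)$. We decrease $r$ if necessary so that $h$ is harmonic in $D$, and we write
\[
\Gamma=\cL h-t\re(1/z),\qquad \Gamma_y=\cL h_0(y,\cdot).
\]
The function $h_0$ has the properties (a) and (b) of Lemma~\ref{prop}.

\smallskip
\emph{Step 1. $\Gamma$ lies between two initial values.} Since $p^\ep=1+O(z)$, we can fix $\rho<r$ so small that $\partial_yh_0\ge1/2$ and $\partial_y\Gamma_y\ge1/2$ on $|z|=\rho$. Put
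\[
g=h_0(y,\cdot)-h+\frac t3\re\frac1z,\qquad\hbox{so that}\qquad \cL g=\Gamma_y-\Gamma .
\]
Let $y$ be large and negative. By (A2) and (b), $g$ and $\cL g$ are bounded above for $|z|\ge\rho$. They are negative on $|z|=\rho$. By (A3) and Lemma~\ref{trunc}, $(\cL g)^+$ is subharmonic. So Lemma~\ref{max} applies with $c=0$. The same argument applies to $-g$ when $y$ is large and positive. We obtain $y_-<y_+$ such that
\begin{equation}\label{sand}
\Gamma_{y_-}\le\Gamma\le\Gamma_{y_+}\qquad\hbox{in }\HH\cap\{|z|\ge\rho\}.
\end{equation}
If $h$ is a limit of $h^\ep$ and $t>0$, then by (a) and (c) we may take $y_\pm=x\pm Ct$.

\smallskip
\emph{Step 2. Comparison of two solutions.} Let $h'$ be a second solution, with corresponding function $\Gamma'$, and choose $y_\pm$ valid for both. We claim that $(\Gamma-\Gamma')^+$ is subharmonic in $\HH$. For $|z|<r$ this is clear, because $\Gamma-\Gamma'$ is harmonic there.

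Fix $\delta>0$. Let $\chi$ be a test function as in (\ref{kato}), supported in $\HH\cap\{|z|>\rho\}$ and vanishing on $\{\Gamma-\Gamma'\le\delta\}$. By (a) there is a partition $(y_k)$ of $[y_-,y_+]$ such that consecutive functions $\Gamma_{y_k}$ differ by at most $\delta/2$ on the support of $\chi$. Put
\[
w_k=\min\{(\Gamma-\Gamma_{y_k})^+,(\Gamma_{y_k}-\Gamma')^+\},\qquad
\chi_k=\frac{\chi\,w_k}{\max\{\sum_lw_l,\ \delta/4\}} .
\]
By (\ref{sand}), $\sum_lw_l\ge\delta/4$ wherever $\chi>0$. Hence $\sum_k\chi_k=\chi$.

Each $\chi_k$ is an admissible test function both for $\Gamma-\Gamma_{y_k}$ and for $\Gamma_{y_k}-\Gamma'$. Adding the two inequalities (\ref{kato}) and summing over $k$ gives $\int\nabla(\Gamma-\Gamma')\cdot\nabla\chi\le0$. So $(\Gamma-\Gamma'-\delta)^+$ is subharmonic, and the claim follows as $\delta\to0$.

\smallskip
\emph{Step 3. Conclusion.} Let $y$ and $y'$ be the points given by (A2) for $h$ and $h'$. Exchanging the two solutions if necessary, we may assume $y\le y'$. By (b), the functions $g=h-h'$ and $\cL g=\Gamma-\Gamma'$ are bounded above. By (A1), $g(0)=0$. Lemma~\ref{max}, with $\rho\to0$, gives $g\le0$ in $D$. Since $g$ is harmonic and vanishes at the origin, $g\equiv0$.

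\subsection{Weak limits}

We end the proof of Theorem~\ref{main}. We use the abbreviations $\mathsf D=\ep\partial_x$ and $\varphi=f_2-f_3$. Equation (\ref{spec}) is equivalent to
\[
\mathsf Dp^\ep+(p^\ep)^2=1-\varphi,\qquad \mathsf D\varphi+p^\ep\varphi=zm .
\]
Expand $p^\ep=1+zp_1+\cdots$ and $\varphi=z\varphi_1+z^2\varphi_2+\cdots$. The coefficients are uniformly bounded, and therefore
\[
\varphi_1=u-\mathsf Du,\qquad (\mathsf D+2)p_1=-\varphi_1,\qquad (\mathsf D+1)\varphi_2=-p_1\varphi_1 .
\]
By (\ref{pq}), $q^\ep=zq_1+\cdots$ with $q_1=\varphi_2-up_1$. In particular $h^\ep(x,t,0)=x$.

Together with Lemma~\ref{prop}, this shows that every subsequential limit satisfies (A1)--(A3). By uniqueness the whole family converges. The identities
\[
2p_1=-u+\mathsf D(u-p_1),\qquad q_1=u^2+\mathsf D\big(up_1-\varphi_2-\tfrac12u^2\big)
\]
then give (\ref{weak}). \qed

To prove Theorem~\ref{slow}, note that for every $R$
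\[
\int_{-R}^R\int_{-R}^R|u_0^\ep(x+\ep\xi)-u_0(x)|\,d\xi\,dx\to0 .
\]
So along a subsequence of any sequence, and for almost every $x$, the function $u_0^\ep(x+\ep\,\cdot)$ tends to the constant $u_0(x)$ in $L^1_{loc}$. Then $m_0^\ep(x+\ep\,\cdot)$ tends to the same constant as a distribution and, being nonnegative, as a measure. By Lemma~\ref{split}(iv), $p^\ep(x,0,z)\to p_0(zu_0(x))$. Dominated convergence gives (\ref{h0}). \qed

\begin{remark}
By (\ref{sand}) and (A3), $h-h_0(y_-,\cdot)$ is subharmonic in $\C$, of order at most $1/3$. The same holds for the increments of $h_0$. Hence, for a signed measure $\mu$ on $[r,\infty)$,
\[
\Gamma=x-t\re\frac1z+\int\log\frac{|1-z/s|^2}{|1+z/s|}\,d\mu(s).
\]
Let $\mu_y$ be the corresponding measure for $\Gamma_y$. Condition (A3) says that $\mu\ge\mu_y$ where $\Gamma>\Gamma_y$, and $\mu\le\mu_y$ where $\Gamma<\Gamma_y$. These are the analogues of the variational inequalities of \cite{LL}.
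\end{remark}

\section{The DP modulation equations and their Riemann invariants}

In this section we define the modulation equations and diagonalize them. Let $E\subset(0,\infty)$ be closed in $\R$. We call $(P,Q)$ a \emph{modulation pair} for $E$ if $P$ and $Q$ are symmetric, harmonic in $\C\setminus E$, of size $O(1+|z|^{1/3})$, and satisfy
\begin{equation}\label{modpair}
P(0)=1,\qquad Q(0)=0,\qquad \cL P(s)=0,\qquad \cL Q(s)=1/s .
\end{equation}
The last two conditions are imposed on the boundary values at almost every $s\in E$. The modulation equations in conservation form are
\begin{equation}\label{ffm}
\partial_tP=\partial_xQ .
\end{equation}
For $0<\lambda_1<\dots<\lambda_{2N+1}$ we put
\[
E_\lambda=[\lambda_1,\lambda_2]\cup\dots\cup[\lambda_{2N-1},\lambda_{2N}]\cup[\lambda_{2N+1},\infty).
\]

\begin{theorem}\label{RI}
The set $E_\lambda$ has exactly one modulation pair $P(z;\lambda)$, $Q(z;\lambda)$, and $\cL P>0$ in $\HH\setminus E_\lambda$. The speeds
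\begin{equation}\label{speeds}
v_j(\lambda)=-\lim_{s\to\lambda_j,\ s\in\R\setminus E_\lambda}\frac{\cL Q(s;\lambda)-1/s}{\cL P(s;\lambda)}
\end{equation}
are finite, real and smooth in $\lambda$. A $C^1$ function $\lambda(x,t)$ satisfies (\ref{ffm}) if and only if it satisfies the hyperbolic system (\ref{whitham}).
\end{theorem}

To prove the theorem we introduce the Riemann surface $\mathcal R$ with three sheets, in which sheets $1$ and $2$ are glued along $E_\lambda$, and sheets $2$ and $3$ along $-E_\lambda$. It has genus $2N$. It has a single point at infinity, with local parameter $1/\zeta$, where $\zeta=(-z)^{1/3}$ is the principal root on sheet $1$. The involution $\sigma$ that sends $z$ on sheet $j$ to $-z$ on sheet $4-j$ acts there as $\zeta\mapsto-\zeta$.

Let $(g,\tau)$ be $(P,0)$ or $(Q,1)$, and define on the three sheets
\[
g_1=g(z),\qquad g_2=\tau\re(1/z)-g(z)+g(-z),\qquad g_3=-g(-z).
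\]
Near $E_\lambda$ the sum $g_1+g_2$ is harmonic, while $g_1-g_2$ is symmetric, bounded and zero on $E_\lambda$. The same holds for $g_2$ and $g_3$ near $-E_\lambda$. By reflection we obtain a harmonic function on $\mathcal R$ that is odd under $\sigma$. Its only singular parts are $\tau\re(1/z)$ at the origin of sheet $2$, and $\kappa\re\zeta$ at infinity for some real $\kappa$.

Conversely, for real $\tau$ and $\kappa$ there is exactly one odd harmonic function on $\mathcal R$ with these singular parts. It is the real part of an Abelian integral of the second kind with imaginary periods, and it depends smoothly on $\lambda$. By uniqueness it is symmetric, and its sum over the sheets is $\tau\re(1/z)$. So its restriction $g$ to sheet $1$ satisfies $\cL g=\tau/s$ on $E_\lambda$.

Let $P^*$ be this restriction for $\tau=0$, $\kappa=1$. The function $\re\zeta$ is positive on sheet $1$, and
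\[
\cL\re\zeta=\sqrt3\,|z|^{1/3}\sin\big(|\arg z|/3\big)\ge0\qquad\hbox{in }\HH .
\]
Also $(-\cL P^*)^+$ is subharmonic in $\HH$, because $\cL P^*$ vanishes on $E_\lambda$. So Lemma~\ref{max} applies to $-P^*$. Letting $\rho\to0$, we find that $-P^*$, and $-\cL P^*$ in $\HH$, are at most $(-P^*(0))^+$.

If $P^*(0)\le0$, then $P^*$ would have an interior minimum at the origin, which is impossible. Hence $P^*(0)>0$ and $\cL P^*\ge0$, with strict inequality in $\HH\setminus E_\lambda$. The conditions $P(0)=1$ and $Q(0)=0$ now determine the two constants $\kappa=\kappa_P>0$ and $\kappa=\kappa_Q$.

Near $\lambda_j$ use the local parameter $w=\sqrt{\pm(z-\lambda_j)}$, chosen positive in the gap on sheet $1$. The functions $\cL P$ and $\cL Q-\re(1/z)$ are harmonic and odd in $w$, with linear terms $a_j\re w$ and $b_j\re w$. Hopf's lemma gives $a_j>0$. So $v_j=-b_j/a_j$ is real and smooth.

Finally, $\partial_tP-\partial_xQ$, computed at fixed $z$, extends to an odd harmonic function on $\mathcal R$. It has at most simple poles, at $\pm\lambda_j$ and at infinity. The coefficient of the pole at $\lambda_j$ is a nonzero multiple of $a_j\partial_t\lambda_j-b_j\partial_x\lambda_j$. Thus (\ref{ffm}) implies (\ref{whitham}). If (\ref{whitham}) holds, the function is a multiple of $P$, and this multiple is zero because the function vanishes at $z=0$. \qed

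For $N=0$ put $\lambda_1=z_c/u$. The curve is $p-p^3=zu$, and with $p=p_0(zu)$ we have
\begin{equation}\label{genus0}
P=\re p,\qquad Q=u\re(1/p-p),\qquad v_1=4u .
\end{equation}
So (\ref{whitham}) is the Hopf equation. In this case $-2\partial_zP(0)=u$ and $\partial_zQ(0)=u^2$.

\begin{remark}\label{recip}
By (\ref{ffm}), the form $\kappa_P\,dx+\kappa_Q\,dt$ is closed on solutions of (\ref{whitham}). For $N=0$ it equals $u^{1/3}(dx-u\,dt)$. It is the DP counterpart of the averaged reciprocal transformation of \cite{AG}.
\end{remark}

\subsection{The one-phase case}

The smooth periodic travelling waves $u=U((x-ct)/\ep)$ with $m>0$ and $U<c$ satisfy
\[
m=\frac a{(c-U)^3},\qquad U'^2=U^2+b-\frac a{(c-U)^2},\qquad a>0 .
\]
Along a line $x-ct=\mathrm{const}$ the Lax pair has the constant matrix $W=V+(c-U)A$, and
\begin{equation}\label{curve}
\det(\omega-W)=\omega^3-\frac{\omega^2}z-(c^2+b)\omega+az+\frac{c^2}z .
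\end{equation}
Let $d(z)$ be the discriminant of this cubic in $\omega$. Then $z^4d(z)=4c^2+\dots-27a^2z^6$ is a cubic polynomial in $z^2$.

\begin{proposition}\label{one}
For a nonconstant wave, $d$ has three simple positive roots $\lambda_1<\lambda_2<\lambda_3$. The averages of $\re p^\ep$ and $\re q^\ep$ over a period are $P(z;\lambda)$ and $Q(z;\lambda)$.
\end{proposition}

Call the two averages $P$ and $Q$. For this family of solutions $h=Px+Qt$, so the growth bound and the values at $z=0$ are already known. The projectors $\Pi_j$ commute with $W$ and with the monodromy matrix over a period. Both matrices are real for real $z$, and so is $\Pi_3$ for $z>0$.

On a positive interval where $d\ne0$, the eigenlines of $W$ continue analytically across the axis. If $d>0$ they are all real, so $P$ and $Q$ are harmonic across the interval. If $d<0$, the boundary values of $\Pi_1$ and $\Pi_2$ are complex conjugate, and so are the corresponding eigenvalues of both matrices. By (\ref{delta}) this means $\cL P=0$ and $\cL Q=1/s$.

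Hence $(P,Q)$ is a modulation pair for the closure of $\{s>0:d(s)<0\}$. This set has one or three endpoints. If it had only one, then by (\ref{weak}) and (\ref{genus0}) the mean of $U^2$ would equal the square of the mean of $U$, and the wave would be constant. \qed

\section{The Cauchy problem versus the modulation equations}

In this section we show that the limit of Theorem~\ref{slow} obeys the modulation equations. Then we show that classical solutions of the modulation equations are limits.

\subsection{From the limit to the Whitham equations}

Let $u_0$ in Theorem~\ref{slow} be continuous, and decrease $r$ so that $rM<z_c$. The function $h_0$ is continuous in $z\in\C$. By (\ref{sand}) and (A3), $\Gamma-\Gamma_{y_-}$ and $\Gamma_{y_+}-\Gamma$ are subharmonic near $[r,\infty)$. They are upper semicontinuous and their sum is continuous, so both are continuous. With Lemma~\ref{prop}(a), this shows that $\Gamma(x,t,z)$ is jointly continuous for $z\in\HH$.

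For $s>0$ the function
\[
y\mapsto\Gamma_y(s)=\int_0^y(\cL\re p_0)(su_0(\xi))\,d\xi
\]
is $C^1$ and nondecreasing. By Theorem~\ref{RI} and (\ref{genus0}), its critical points are those with $su_0(y)\ge z_c$. Let $Z_s$ be the set of its critical values, which has measure zero. We define the \emph{bands} at $(x,t)$ by
\[
E(x,t)=\{s>0:\ \Gamma(x,t,s)\in Z_s\}.
\]
By (\ref{sand}) and monotonicity, only the critical points in $[x-Ct,x+Ct]$ matter. So the set $\{(x,t,s):s\in E(x,t)\}$ is closed. At $t=0$ we have $E=\{s:su_0(x)\ge z_c\}$.

\begin{theorem}\label{direct}
For almost every $(x,t)$, the functions $P=\partial_xh$ and $Q=\partial_th$ form a modulation pair for $E(x,t)$. They satisfy (\ref{ffm}) in the sense of distributions. Consequently:
\begin{enumerate}
\item[(i)] at almost every point where $E(x,t)=E_\lambda$, the weak limits of $u^\ep$ and $(u^\ep)^2$ are $-2\partial_zP(0;\lambda)$ and $\partial_zQ(0;\lambda)$;
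\item[(ii)] $u^\ep\to\bar u$ strongly in $L^2_{loc}$ on the set where $E(x,t)$ is a half-line;
\item[(iii)] if $E(x,t)=E_{\lambda(x,t)}$ on an open set, with $\lambda\in C^1$, then $\lambda$ solves the Whitham equations (\ref{whitham}) there.
\end{enumerate}
\end{theorem}

By the theorems of Rademacher and Vitali, at almost every $X=(x,t)$ the derivatives $P$ and $Q$ exist for all $z\in D$. Their growth is given by Lemma~\ref{prop}(a), and their values at $z=0$ by (A1). Equation (\ref{ffm}) is the equality of the mixed derivatives of $h$.

Let $s_0\ge r$ and $s_0\notin E(X_0)$. By (\ref{sand}), $\Gamma(X_0,s_0)=\Gamma_{y_0}(s_0)$ for some $y_0$, and $s_0u_0(y_0)<z_c$. Choose $y_1<y_0<y_2$ such that $s_0u_0<z_c$ on $[y_1,y_2]$. Then $\Gamma_{y_2}-\Gamma_{y_1}$ is harmonic near $s_0$, and
\[
\Gamma_{y_1}(z)<\Gamma(X,z)<\Gamma_{y_2}(z)\qquad\hbox{for $(X,z)$ near $(X_0,s_0)$.}
\]
By (A3), $\Gamma(X,\cdot)-\Gamma_{y_1}$ and $\Gamma_{y_2}-\Gamma(X,\cdot)$ are subharmonic near $s_0$. Their sum is harmonic, so both are harmonic. Thus the difference quotients of $h$ at $X_0$ are harmonic near $s_0$, and so are $P$ and $Q$.

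Now fix $s$. The function $\Gamma(\cdot,s)$ is Lipschitz and $Z_s$ is a null set, so
\[
\nabla_X\Gamma(X,s)=0\qquad\hbox{for almost every $X$ with $s\in E(X)$.}
\]
For almost every $X$, the gradient $\nabla_X\Gamma(X,z)=(\cL P,\ \cL Q-\re(1/z))$ is a locally bounded harmonic function off the axis. It therefore has boundary values at almost every $s$. By Fubini's theorem and dominated convergence, these boundary values equal $\nabla_X\Gamma(X,s)$ for almost every $(X,s)$. This proves (\ref{modpair}).

Statements (i) and (iii) now follow from (\ref{weak}) and Theorem~\ref{RI}. In case (ii), formula (\ref{genus0}) shows that the weak limit of $(u^\ep)^2$ is $\bar u^2$, which gives strong convergence. \qed

\subsection{From the Whitham equations to the limit}

\begin{theorem}\label{converse}
Let $\lambda(x,t)$ be a $C^1$ solution of (\ref{whitham}) on $\R\times[0,t_1]$, with values in a compact subset of $\{0<\lambda_1<\dots<\lambda_{2N+1}\}$. Suppose that in Theorem~\ref{main}
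\begin{equation}\label{match}
h_0(y,z)=\int_0^yP(z;\lambda(\xi,0))\,d\xi .
\end{equation}
Then $\partial_xh=P(z;\lambda(x,t))$ and $\partial_th=Q(z;\lambda(x,t))$ for $0\le t\le t_1$.
\end{theorem}

By Theorem~\ref{RI} the form $P\,dx+Q\,dt$ is closed. Let $\tilde h$ be its primitive that vanishes at the origin, and put $\tilde\Gamma=\cL\tilde h-t\re(1/z)$. It suffices to check (A1)--(A3) for $\tilde h$ at a given point $X=(x,t)$.

Condition (A1) is clear. Since $\kappa_P$ is bounded below, the primitive of the form in Remark~\ref{recip} takes the same value at $X$ as at some point $(y,0)$. The terms in $\re\zeta$ then cancel in $\tilde h(X,\cdot)-h_0(y,\cdot)$, and (A2) follows.

For (A3), the function $F=\tilde\Gamma(X,\cdot)-\Gamma_y$ is continuous in $\HH$ and harmonic off the real axis. We show that it is subharmonic near any $s_0>0$ with $F(s_0)>0$. The case $F(s_0)<0$ is symmetric, and at the zeros of $F$ the mean value inequality for $|F|$ is trivial.

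Put $\alpha=\tilde\Gamma(\cdot,s_0)$. This is a $C^1$ function on the strip. Its gradient vanishes where $s_0\in E_{\lambda}$, and $\alpha_x>0$ elsewhere. By (\ref{speeds}) and compactness, $|\alpha_t|\le c\,\alpha_x$ for some constant $c$. Therefore
\[
\alpha(y,0)<\alpha(X)\le\alpha(x+ct,0).
\]
Choose a number $l$ strictly between $\alpha(y,0)$ and $\alpha(X)$ that is not a critical value of $\alpha(\cdot,0)$. Then $l=\alpha(\xi,0)$ for some $\xi>y$.

Follow the level curve $\{\alpha=l\}$ from $(\xi,0)$. Its speed is at most $c$, and it continues as long as $\alpha_x>0$. Suppose that it reaches a first point where $\alpha_x=0$. There $\lambda_j=s_0$ for some $j$. Along the $j$-th characteristic through this point we have $\lambda_j=s_0$, so $\nabla\alpha=0$. Following this characteristic back to $t=0$ shows that $l$ is a critical value of $\alpha(\cdot,0)$, a contradiction.

Hence the curve reaches a point $X'=(x',t)$, with $x'<x$, and along it a whole neighbourhood of $s_0$ stays outside $E_\lambda$. Write
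\[
F=\big(\tilde\Gamma(X,\cdot)-\tilde\Gamma(X',\cdot)\big)+\big(\tilde\Gamma(X',\cdot)-\Gamma_\xi\big)+\big(\Gamma_\xi-\Gamma_y\big).
\]
The middle term is harmonic near $s_0$. The other two are integrals of $\cL P$ with respect to a positive measure. The function $\cL P$ is subharmonic in $\HH$, because it is nonnegative, vanishes on $E_\lambda$ and is harmonic elsewhere. So $F$ is subharmonic near $s_0$. \qed

For $N=0$, condition (\ref{match}) is (\ref{h0}). Thus if $u_0\in C^1$ has a bounded derivative and $\inf u_0>0$, then $u^\ep$ converges strongly to the solution of the Hopf equation up to the breaking time.

We conclude with the case $N=1$. Let $(a,b,c)$ depend smoothly on $x$, with bounded derivatives, and range over a compact set of parameters of nonconstant periodic waves. Let $k(x)$ be the wave number and $\mathsf m(\theta;x)$ the momentum of the corresponding wave, as a $2\pi$-periodic function of the phase $\theta$. Consider the modulated wave
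\begin{equation}\label{train}
m_0^\ep(x)=\mathsf m\Big(\frac1\ep\int_0^xk(\xi)\,d\xi;\ x\Big).
\end{equation}

\begin{corollary}
Let $\lambda(x,0)$ be the positive roots of the discriminant of (\ref{curve}). Let $\lambda(x,t)$ be the solution of the one-phase equations (\ref{whitham}) with these data, on any interval $[0,t_1]$ on which it is as in Theorem~\ref{converse}. Then the solution of DP with data (\ref{train}) satisfies, on this interval,
\[
\re p^\ep\rightharpoonup P(z;\lambda),\qquad \re q^\ep\rightharpoonup Q(z;\lambda),\qquad z\in D,
\]
\[
u^\ep\rightharpoonup-2\partial_zP(0;\lambda),\qquad (u^\ep)^2\rightharpoonup\partial_zQ(0;\lambda).
\]
\end{corollary}

The data (\ref{train}) satisfy (\ref{hyp}). By Lemma~\ref{split}(iv), $p^\ep(x,0,z)$ differs by $o(1)$ from the same quantity for the periodic wave with parameters frozen at $x$ and with the same phase. Averaging over the phase and using Proposition~\ref{one} gives (\ref{match}). Theorems~\ref{main} and~\ref{converse} then give the result. \qed

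\end{document}
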